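\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,amsmath,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\epsilon}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fB}{\mathfrak{B}}
\renewcommand{\Re}{\operatorname{Re}}
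\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Density of states of the white noise Anderson Hamiltonian]{Density of states of the white noise Anderson Hamiltonian in 2D and 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the renormalized Anderson Hamiltonian with white noise potential has a smooth density of states at every energy, in dimensions two and three. In dimension two we give an exact formula in terms of the self-intersection local time of a Brownian loop. It shows that the density is increasing and real analytic, with complex singularities located by the free energy of the Edwards polymer. In dimension three the proof replaces part of the noise by damped two-level systems, and it does not use localization.
\end{abstract}

\maketitle

\section{Introduction and main results}

Consider the Anderson Hamiltonian in dimension $d\in\{2,3\}$, given formally by
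\begin{equation}\label{e.H}
H=-\tfrac12\Delta-\dot W(x)+\infty,\qquad x\in\R^d,
\end{equation}
where $\dot W$ is a spatial white noise and the infinite constant stands for a renormalization. A coupling constant in front of $\dot W$ can be removed by scaling, so \eqref{e.H} covers every disorder strength. The equation $\partial_tu=-Hu$ is the parabolic Anderson model constructed in \cite{HL15,HL18}.

In $d=2$, Gu and Xu \cite{GX} expressed the moments of $u$ through an annealed Brownian polymer, and Gu and Huang \cite{GH} did the same for its Wiener chaos coefficients. These formulas are limited to small times, and in $d=3$ the moments are infinite. The spectral counterpart of the first moment is the integrated density of states $N$, which makes sense at all energies in both dimensions. In $d=1$ it is explicit \cite{FN}. In $d=2,3$ it was constructed by Matsuda \cite{Ma} and by Matsuda and van Zuijlen \cite{MZ}, who studied its behavior at $\pm\infty$. The goal of this paper is to determine its regularity at finite energies.

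In three dimensions one expects a transition from localized to extended states. Whether $N$ stays smooth through such a transition is a classical question, posed for the lattice model by Simon \cite{Si}. Wegner's argument \cite{We} gives local Lipschitz continuity for many function-valued Gaussian potentials \cite{FHLM}. Higher regularity on $\Z^d$ or $\R^d$, $d\ge2$, has been obtained at large disorder or in the localized regime \cite{CFS,BCKP,DKM}, and for Cauchy and related heavy-tailed potentials \cite{Ll,DFS}. The weak disorder expansions of \cite{Po,HK} inside the free spectrum require an infrared cutoff. None of these results applies to \eqref{e.H}.

\subsection{The operator and its integrated density of states}

Let $\varphi$ be a smooth, even, compactly supported probability density, and put $\varphi_\eps=\eps^{-d}\varphi(\cdot/\eps)$. For an open cube $\Lambda$, let
\[
H_\eps^\Lambda=-\tfrac12\Delta-\varphi_\eps\star\dot W+C_\eps
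\]
with Dirichlet boundary conditions. Write $\Lambda_r=(-r/2,r/2)^d$. We use the following known facts.

\begin{itemize}
\item[(F1)] There are constants $C_\eps$, independent of $\Lambda$, such that $H^\Lambda_\eps$ converges in probability, in the norm resolvent sense, to a self-adjoint operator $H^\Lambda$ that is bounded below and has compact resolvent. The ordered eigenvalues converge as well \cite{La,MZ}; see also \cite{AC,CZ} for $d=2$.
\item[(F2)] For each $\Lambda$, the lowest eigenvalue satisfies $\PP[\lambda_1(H^\Lambda)\le-x]\le \exp(-cx^{2-d/2})$ for all large $x$ \cite[Theorem 2]{La}.
\item[(F3)] Let $\cN(\Lambda,E)$ be the number of eigenvalues of $H^\Lambda$ in $(-\infty,E]$. There is a deterministic, right-continuous, nondecreasing function $N$ such that $r^{-d}\cN(\Lambda_r,E)\to N(E)$ almost surely along the integers, at each continuity point $E$. Moreover $N(E)\le C(1+E_+)^{d/2}$ \cite{MZ}.
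\end{itemize}
By (F1), the family $(H^\Lambda)$ is translation covariant in law, and $H^\Lambda$ depends only on the noise in an arbitrarily small neighborhood of $\Lambda$. We also write $N(dE)$ for the measure with distribution function $N$. Its density $n=N'$, when it exists, is the \emph{density of states}.

\subsection{Brownian loops and their self-intersection local time}

Let $d=2$, let $q_t$ be the heat kernel, and let $b$ be a Brownian bridge from $0$ to $0$ of duration $t$. The limit
\begin{equation}\label{e.beta}
\beta_t=\lim_{\eps\to0}\Big(\int_0^t\int_0^s q_\eps(b_s-b_u)\,du\,ds-\frac{t}{2\pi}\log\frac1\eps\Big)
\end{equation}
exists in $L^2$ \cite[Section 3]{Ma}. The centered variable $\gamma:=\beta_1$ is the renormalized self-intersection local time of the unit loop. By scaling, $\beta_t$ has the law of $t\gamma+\frac t{2\pi}\log t$.

The constant $C_\eps$ is determined up to a finite shift of the energy, which we fix as in \cite{Ma}. It is shown in \cite[Sections 3 and 4]{Ma} that, for some $t_0>0$,
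\begin{equation}\label{e.laplace}
\int_\R e^{-tE}N(dE)=\frac{\EE[e^{\beta_t}]}{2\pi t}=\frac{t^{t/2\pi}}{2\pi t}\,\EE[e^{t\gamma}]<\infty,\qquad 0<t<t_0.
\end{equation}
The weight $e^{\beta_t}$ defines the loop version of the self-attracting polymer in \cite{GH}. The opposite sign gives the self-repelling Edwards polymer. Its partition function and its growth rate are
\[
Z(t):=\EE[e^{-\beta_t}]=t^{-t/2\pi}\EE[e^{-t\gamma}],\qquad
E_*:=\inf\Big\{E:\int_0^\infty e^{-tE}Z(t)\,dt<\infty\Big\}.
\]
Lemma~\ref{l.Z} shows that $E_*$ is finite. Finally, let $\xi$ be independent of $\gamma$, with the totally skewed $1$-stable (Landau) law
\[
\EE[e^{-t\xi}]=t^{t/2\pi},\qquad t>0.
\]
We can now state the main results.

\begin{theorem}\label{t.2d}
Let $d=2$.
\begin{itemize}
\item[(i)] The density of states exists, and for every $E\in\R$,
\begin{equation}\label{e.formula}
n(E)=\frac1{2\pi}\,\PP[\xi-\gamma\le E].
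\end{equation}
\item[(ii)] The function $n$ extends holomorphically to the strip $|\Im E|<\frac14$. On $\R$ it increases strictly from $0$ to the free value $\frac1{2\pi}$.
\item[(iii)] It also extends holomorphically to the half-plane $\Re E>E_*$, where
\begin{equation}\label{e.edwards}
n'(E)=\frac1{2\pi^2}\int_0^\infty e^{-tE}\sin(t/2)\,Z(t)\,dt.
\end{equation}
This extension is singular at the two points $E_*\pm \frac i2$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{t.3d}
Let $d=3$. The density of states exists and belongs to $C^\infty(\R)$.
\end{theorem}

\begin{remark}
In $d=2$, a coupling constant $\lambda$ multiplies all energies by $\lambda^2$, up to a shift. The widest strip of analyticity then has half-width between $\lambda^2/4$ and $\lambda^2/2$. The singularities in (iii) lie at distance exactly $\lambda^2/2$ from the real axis, which is the damping rate of a plane wave given by Fermi's golden rule.
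\end{remark}

\begin{remark}
The closest earlier result to Theorem~\ref{t.2d}, besides \eqref{e.laplace}, is due to Gu, Komorowski and Ryzhik \cite{GKR}. They represented the averaged Schr\"odinger wave function in $d=2$, for small times, through a self-intersection local time with imaginary coupling. The factor $e^{-t/4}$ behind (ii) already appears in their formula. The formal link between the density of states and self-avoiding walks is classical in physics, see e.g.\ \cite{BP}.
\end{remark}

\begin{remark}
In $d=3$ the Laplace transform of $N$ is infinite, and the proof of Theorem~\ref{t.3d} follows a different route. It borrows two general ideas: the use of damped auxiliary modes in open quantum systems \cite{Ga}, and the commutator estimates of hypocoercivity \cite{Vi}. The theorem covers any mobility edge that $H$ may have, but it says nothing about the spectral type. We do not prove that $n$ is analytic in $d=3$.
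\end{remark}

\section{Proof of Theorem~\ref{t.2d}}

Put $Y=\xi-\gamma$. For $0<t<t_0$, formula \eqref{e.laplace} reads
\[
\int_\R e^{-tE}N(dE)=\frac{\EE[e^{-tY}]}{2\pi t}=\int_\R e^{-tE}\,\frac{\PP[Y\le E]}{2\pi}\,dE.
\]
A measure is determined by its Laplace transform on an interval where the transform is finite. This proves (i).

On the quadrant $\{\tau=-x+iy: x,y\ge0\}$, with $\arg\tau\in[\frac\pi2,\pi]$, define
\[
\Psi(\tau)=\exp\Big(\frac{\tau\log\tau}{2\pi}\Big)\EE[e^{\tau\gamma}].
\]
By Lemma~\ref{l.Z}, $\Psi$ is continuous, and it is holomorphic in the interior. The Laplace transform of $\xi$ continues to $\Re\tau\ge0$, so $\Psi(iy)=\EE[e^{-iyY}]$. Since $\Re(\tau\log\tau)\le-x\log x-\pi y/2$, we have
\begin{equation}\label{e.Psi}
|\Psi(-x+iy)|\le Z(x)e^{-y/4}\le Ce^{Cx-y/4},
\end{equation}
with $Z(0)=1$. Hence
\[
G(z):=\int_0^{i\infty}e^{\tau z}\Psi(\tau)\,d\tau
\]
is holomorphic for $\Im z>-\frac14$. By Fourier inversion, $Y$ has the density
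\begin{equation}\label{e.nprime}
2\pi n'(E)=\frac{1}{2\pi i}\Big(G(E)-\overline{G(\bar E)}\Big).
\end{equation}
The right side is holomorphic for $|\Im E|<\frac14$. A real analytic probability density has only isolated zeros, so $n$ is strictly increasing. This proves (ii).

Let $\mathscr L(w)=\int_0^\infty e^{-tw}Z(t)\,dt$ for $\Re w>E_*$. If $\Re z$ is large and $\Im z>-\frac14$, then \eqref{e.Psi} allows us to rotate the contour in $G$ onto the negative real axis. There $\Psi(-t)=e^{-it/2}Z(t)$, so
\[
G(z)=-\mathscr L(z+i/2).
\]
By analyticity this holds whenever $\Re z>E_*$ and $\Im z>-\frac14$. Inserting it in \eqref{e.nprime} gives \eqref{e.edwards}. Near $E_*+\frac i2$, within the half-plane, we get
\[
4\pi^2 i\,n'(E)=G(E)+\mathscr L(E-i/2).
\]
The first term is holomorphic in a full neighborhood of $E_*+\frac i2$. The second is singular at that point, because the Laplace transform of a nonnegative function is singular at its abscissa of convergence \cite[Chapter II, Theorem 5b]{Wi}. The point $E_*-\frac i2$ follows by conjugation. \qed

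\section{Proof of Theorem~\ref{t.3d}}

The idea is to replace some Gaussian coefficients of the noise by non-Hermitian $2\times2$ matrices, without changing the averaged resolvent by more than a negligible amount. Each matrix produces damping, at the price of a small amplification. The damping wins wherever the noise is locally well behaved. Since white noise always has bad regions, we weaken the matrices gradually near those regions and use a second family, on a larger scale, to damp the states trapped there.

Fix a bounded open interval $I$. Let $K$ be a large integer and set
\[
R=K^{4/5},\quad A=K^{9/10},\quad L=K^4,\quad r=\lceil \exp(K^{3/2})\rceil,\quad \kappa_*=2^{-K},
\]
so that $R\ll A\ll K\ll\log r\ll R^2$. Let $\Lambda=\Lambda_r$. The constants $c,C$, and those implicit in $\les$, may depend on $I$ and on fixed cutoff functions, but not on $K$ or $\eps$. Distances in $\Z^3$ are measured in the sup norm.

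Fix $\chi\in C_c^\infty((-3,3)^3)$ with $0\le\chi\le1$ and $\chi=1$ on $[-2,2]^3$. We use two families of bumps $\chi_\alpha$, with amplitudes $a_\alpha$:
\begin{itemize}
\item the \emph{small bumps} $\chi(\cdot-j)$, $j\in\Z^3$, with amplitude $a$;
\item the \emph{large bumps} $\chi(\cdot/L-k)$, $k\in\Z^3$, with amplitude $aL^{-3/2}$.
\end{itemize}
We keep only the $O(r^3)$ bumps whose supports meet $\Lambda$, and denote by $J$ the set of the remaining indices $j$.Each family has bounded overlap. We can therefore fix a constant $a\in(0,1)$ such that $\sum_\alpha a_\alpha^2|\la\chi_\alpha,u\ra|^2\le\|u\|^2$ for all $u\in L^2(\R^3)$. On an enlarged probability space we may then write
\[
-\dot W=X+\dot W',\qquad X=\sum_\alpha a_\alpha\omega_\alpha\chi_\alpha,
\]
where the $\omega_\alpha$ are independent standard Gaussians, independent of the Gaussian field $\dot W'$. For a cube $B$, put $h^B=H^B-X$, and let $h=h^\Lambda$. Since $\varphi_\eps\star X\to X$ uniformly, $h^B$ is the limit, in the sense of (F1), of $-\frac12\Delta+\varphi_\eps\star\dot W'+C_\eps$. Thus it depends only on $\dot W'$.

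Let $B_j=j+(-2,2)^3$. The set of \emph{bad sites} is
\[
\fB=\{j\in J:\lambda_1(h^{B_j})\le-2R\}.
\]
Let $\cS$ be the event that, for each large bump $k$, the cube $Lk+[-3L,3L]^3$ contains at most $K^2$ bad sites. We assign a rate $\kappa_\alpha$ to each bump:
\[
\kappa_j=\min\big(\kappa_*,\ \kappa_*^2\,2^{\operatorname{dist}(j,\fB)}\big)\ \text{ for small bumps},\qquad
\kappa_\alpha=\kappa_*^2\ \text{ for large bumps}.
\]
For a rate $\kappa$, put $\delta=\kappa^3/A$ and
\[
T_\kappa=\begin{pmatrix}0&\kappa\\ \kappa&-2i\kappa\end{pmatrix}+i\delta .
\]
Let $e_0,e_1$ be the standard basis of $\C^2$. The matrix $T_\kappa+i(\kappa-\delta)$ is nilpotent, so
\begin{equation}\label{e.T}
\la e_0,e^{-i\ell T_\kappa}e_0\ra=(1+\kappa\ell)e^{-(\kappa-\delta)\ell}.
\end{equation}
Let $\mathbb D=\{w\in\C:|w|\le R,\ \Im w\le0\}$. For $w=(w_\alpha)$ with all $w_\alpha\in\mathbb D$, define
\[
\bH_w=h+\sum_\alpha a_\alpha\chi_\alpha\,(w_\alpha+T_{\kappa_\alpha})\quad\text{on}\quad L^2(\Lambda)\otimes\bigotimes_\alpha\C^2,
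\]
where $T_{\kappa_\alpha}$ acts on the factor $\alpha$. Put $\mathbf e=\bigotimes_\alpha e_0$. Finally, let $P$ be the spectral projection of $h$ on $(-\infty,r]$, and define the measure
\[
m(dE)=r^{-3}\,\EE\big[1_\cS\tr\big(P\,1_{dE}(H^\Lambda)\,P\big)\big].
\]

The theorem follows from the next three lemmas, which hold for all large $K$. We write $\fg$ for the standard Gaussian density and for its law.

\begin{lemma}\label{l.gauss}
For each $\kappa\in(0,\kappa_*]$ there are a probability measure $\nu_\kappa$ on $\mathbb D$ and a signed measure $\mu_\kappa$ on $\R$ such that $\|\mu_\kappa-\fg\|_{TV}\le e^{-cR^2}$ and
\[
\int_\R e^{-i\ell v}\mu_\kappa(dv)=\int_{\mathbb D}\la e_0,e^{-i\ell(w+T_\kappa)}e_0\ra\,\nu_\kappa(dw)\qquad\text{for all }\ell\ge0.
\]
\end{lemma}

\begin{lemma}\label{l.gap}
On the event $\cS$, for all $w$ as above and all $z$ with $|\Re z|\le R$ and $0\le\Im z\le1$,
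\[
\|(\bH_w-z)^{-1}\|\le\kappa_*^{-6}.
\]
\end{lemma}

\begin{lemma}\label{l.trunc}
We have $r^{-3}\EE[\tr P]\les r^2$. Moreover, for $\phi\in C_c^1(I)$,
\[
\Big|\int\phi\,dN-\int\phi\,dm\Big|\les r^{-1/2}\|\phi'\|_\infty .
\]
\end{lemma}

\noindent\emph{Proof of Theorem~\ref{t.3d}}. Condition on $\dot W'$, and suppose that $\cS$ occurs. For real $\omega=(\omega_\alpha)$ write $H(\omega)=h+\sum a_\alpha\omega_\alpha\chi_\alpha$. Put $\mu=\bigotimes\mu_{\kappa_\alpha}$ and $\nu=\bigotimes\nu_{\kappa_\alpha}$. We claim that, as operators on $L^2(\Lambda)$,
\begin{equation}\label{e.dilation}
\int e^{-isH(\omega)}\mu(d\omega)=\int\la\mathbf e,e^{-is\bH_w}\mathbf e\ra\,\nu(dw),\qquad s\ge0.
\end{equation}
Suppose first that each $\chi_\alpha$ is replaced by a nonnegative function with finitely many values. Apply the Trotter formula to separate $h$ from the potential. Each Trotter product is a finite sum of terms, in which an operator on $L^2(\Lambda)$ is multiplied by $\prod_\alpha e^{-i\ell_\alpha\omega_\alpha}$ on the left side of \eqref{e.dilation}, and by $\prod_\alpha\la e_0,e^{-i\ell_\alpha(w_\alpha+T_{\kappa_\alpha})}e_0\ra$ on the right side. The operators and the numbers $\ell_\alpha\ge0$ are the same on both sides, so Lemma~\ref{l.gauss} equates the averages.

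The imaginary part of the potential in $\bH_w$ is at most $\frac12$, so all these products have norm at most $e^{s/2}$. Dominated convergence, followed by uniform approximation of the bumps, gives \eqref{e.dilation}.

Taking the Laplace transform in $s$, we obtain, for $\Im z>\frac12$,
\[
\int\tr\big[P(H(\omega)-z)^{-1}P\big]\mu(d\omega)=\int\tr\big[P\la\mathbf e,(\bH_w-z)^{-1}\mathbf e\ra P\big]\nu(dw).
\]
The left side is holomorphic for $\Im z>0$. By Lemma~\ref{l.gap} and a Neumann series, the right side is holomorphic in
\[
U=\{z:|\Re z|<R,\ -\kappa_*^6/2<\Im z<1\},
\]
and it is bounded there by $2\kappa_*^{-6}\tr P$. So the identity holds throughout the upper half of $U$.

Multiply the right side by $r^{-3}1_\cS$, average over $\dot W'$, and call the result $M(z)$. By Lemma~\ref{l.trunc}, $M$ is holomorphic on $U$ with $|M|\les r^2\kappa_*^{-6}$. Since $\|\mu-\bigotimes\fg\|_{TV}\les r^3e^{-cR^2}$, we have, for $z\in U$ with $\Im z=r^{-3}$,
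\begin{equation}\label{e.stieltjes}
\Big|\int\frac{m(dE)}{E-z}-M(z)\Big|\les r^8e^{-cR^2}\les r^{-1}.
\end{equation}

Let $\zeta\in C_c^\infty(I)$ satisfy $\|\zeta^{(p)}\|_\infty\le C^{p+1}(p!)^2$ for all $p$. Such a function can be chosen equal to $1$ on any given compact subinterval. For large $t$, put
\[
\phi(E)=\zeta(E)e^{-itE},\qquad K=\lfloor\tfrac1{12}\log_2t\rfloor,
\]
so that $t\kappa_*^6\ge\sqrt t$. Convolution with the Poisson kernel at height $r^{-3}$ changes $\phi$ by $O(tr^{-3})$ in the sup norm, and $m(\R)\les r^2$. Hence Lemma~\ref{l.trunc} and \eqref{e.stieltjes} give
\[
\int\phi\,dN=\frac1\pi\int\zeta(E)e^{-itE}\,\Im M(E+ir^{-3})\,dE+O(tr^{-1/2}).
\]
The function $E\mapsto\Im M(E+ir^{-3})$ extends holomorphically to the $\kappa_*^6/4$-neighborhood of $I$, with the bound $Cr^2\kappa_*^{-6}$. Using Cauchy's estimates and $p$ integrations by parts, we bound the integral on the right by
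\[
Cr^2\kappa_*^{-6}\,(p!)^2\Big(\frac{C}{t\kappa_*^6}\Big)^p.
\]
With $p\asymp ct^{1/4}$, this is $O(\exp(-ct^{1/4}))$. We conclude that
\[
\Big|\int\zeta(E)e^{-itE}N(dE)\Big|\les\exp\big(-c(\log t)^{3/2}\big).
\]
Negative $t$ follow by conjugation. The Fourier transform of $\zeta(E)N(dE)$ thus decays faster than any power, so this measure has a smooth density. Since $I$ is arbitrary, the proof is complete. \qed

\medskip

\noindent\emph{Proof of Lemma~\ref{l.gauss}}. We first divide the Gaussian characteristic function by \eqref{e.T}. The quotient corresponds to a density with tails of order $\delta/v^2$, and we then move these tails onto the boundary of $\mathbb D$.

Let $\omega$ be a standard Gaussian, and let $\mathscr E$ be an independent exponential variable of mean one. Put $b=\kappa-\delta$ and $Y=b-\kappa\mathscr E$. Then
\[
Y\le1,\qquad \EE[Y]=-\delta,\qquad \EE[|Y|^p]\le C_p\kappa^p,\qquad \EE[e^{\ell Y}]=\frac{e^{b\ell}}{1+\kappa\ell}\quad(\ell\ge0).
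\]
Define the even function
\[
p(v)=\frac1\pi\int_0^\infty\cos(\ell v)\,e^{-\ell^2/2}\,\EE[e^{\ell Y}]\,d\ell .
\]
Expand $\EE[e^{\ell Y}]=1-\delta\ell+\frac12\EE[Y^2]\ell^2+\dots$, with a remainder of order $\kappa^3\ell^3$. Integrate the linear term and the remainder by parts four times. For $|v|\le R$, this gives
\[
p(v)=\fg(v)\big(1+O(\kappa^2R^2)\big)+\frac{\delta}{\pi(1+v^2)}+O\Big(\frac{\kappa^3}{1+v^4}\Big).
\]
Let $C_1$ be a large constant. For $|v|\le C_1\sqrt A$ the first term dominates, since $\fg(v)\ge e^{-CA}\gg\kappa^3$. For $|v|\ge C_1\sqrt A$ the last term is at most a fifth of the second, since $\kappa^3=A\delta$. Consequently,
\begin{equation}\label{e.plower}
p(v)\ge\frac{2\delta}{\pi R^2}\qquad\text{for }|v|\le R/2.
\end{equation}

To describe the tails, let
\[
\tau_{x,y}(v)=\frac{-y}{\pi((v-x)^2+y^2)}.
\]
For $y<0$ this is the Poisson kernel, and its $L^1$ norm is $1$ for every $y\ne0$. Using $e^{y|\ell|}=2\cosh(y\ell)-e^{-y|\ell|}$ when $y>0$, we find
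\[
p(v)=\EE[\tau_{\omega,Y}(v)]+2\,\EE[1_{\{Y>0\}}\Re\fg(v+iY)].
\]
In particular $\|p\|_{L^1}\les1$. Let $\EE'$ be the expectation restricted to the event $\{|\omega|\le R/4,\ |Y|\le1\}$, and put $\tau=\EE'[\tau_{\omega,Y}]$. Then
\begin{equation}\label{e.ptail}
\int_{|v|>R/2}|p-\tau|\,dv\les e^{-cR^2}.
\end{equation}
The function $\tau$ is holomorphic for $|\zeta|>R/3$, where
\[
\tau(\zeta)=\sum_{n\ge1}\tau_n\zeta^{-n-1},\qquad \tau_n=-\frac1\pi\EE'[\Im(\omega+iY)^n].
\]
We have $\tau_1=(1+o(1))\delta/\pi$ as $K\to\infty$, uniformly in $\kappa$, and $\tau_2=0$ by symmetry. For $n\ge3$ we use
\[
\Im(\omega+iY)^n=n\omega^{n-1}Y+O\big(n^3|Y|^3(R/3)^{n-3}\big)
\]
and the independence of $\omega$ and $Y$ to get $|\tau_n|\les n^3\kappa^3(R/3)^{n-3}$. Since $R^2\gg A$,
\begin{equation}\label{e.dominant}
\sum_{n\ge3}n|\tau_n|(R/2)^{1-n}\les\kappa^3R^{-2}=o(\tau_1).
\end{equation}

Put $\tau^*(\zeta)=\sum_{n\ge1}\tau_nR^{-2n}\zeta^{n-1}$, which is holomorphic near $\mathbb D$. Let $\Gamma$ be the lower semicircle from $-R$ to $R$, and let $F(\zeta)=e^{-i\ell\zeta}$ with $\ell\ge0$. By Cauchy's theorem,
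\[
\int_{|v|>R}F\tau\,dv=-\int_\Gamma F\tau\,d\zeta,\qquad \int_{-R}^RF\tau^*\,dv=\int_\Gamma F\tau^*\,d\zeta .
\]
Computing $(\tau^*-\tau)\,d\zeta$ on $\Gamma$, we deduce that
\begin{equation}\label{e.sweep}
\int_\R F\,\big(p\,1_{\{|v|\le R/2\}}+\tau\,1_{\{|v|>R/2\}}\big)\,dv=\int_{\mathbb D}F\,d\tilde\nu,
\end{equation}
where the real measure $\tilde\nu$ has the following densities:
\[
\begin{array}{ll}
p(v)-\tau^*(v)&\text{for real }|v|\le R/2,\\[3pt]
\sum_n\tau_nv^{-n-1}\big(1-(v/R)^{2n}\big)&\text{for real }R/2<|v|\le R,\\[3pt]
2\sum_n\tau_nR^{-n}\sin(n\theta)&\text{at }Re^{-i\theta}\text{, with respect to }d\theta\text{ on }(0,\pi).
\end{array}
\]
The first is nonnegative by \eqref{e.plower}, because \eqref{e.dominant} gives $\tau^*(v)=(1+o(1))\delta/(\pi R^2)$. The other two are nonnegative by \eqref{e.dominant}, using $1-x^n\le n(1-x)$ on $[0,1]$ and $|\sin n\theta|\le n\sin\theta$ on $[0,\pi]$.

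By \eqref{e.ptail} and \eqref{e.sweep} with $\ell=0$, the mass of $\tilde\nu$ is $1+O(e^{-cR^2})$. Let $\nu_\kappa$ be its normalization. Then, for $\ell\ge0$,
\[
\int e^{-i\ell w}\nu_\kappa(dw)=e^{-\ell^2/2}\frac{e^{b\ell}}{1+\kappa\ell}+\int e^{-i\ell v}\varrho(v)\,dv,\qquad\|\varrho\|_{L^1}\les e^{-cR^2},
\]
with $\varrho$ real. Now multiply by \eqref{e.T}. For $\ell\ge0$, that expression is the Fourier transform of
\[
k(v)=\frac1\pi\Re\Big[\frac1{b-iv}+\frac\kappa{(b-iv)^2}\Big],\qquad \|k\|_{L^1}\le3.
\]
The lemma follows with $\mu_\kappa=\fg+k\star\varrho$. \qed

\medskip

\noindent\emph{Proof of Lemma~\ref{l.gap}}. By (F1) along a subsequence, it suffices to prove the bound when $h=-\frac12\Delta+V$, where $V$ is a bounded real function and
\begin{equation}\label{e.good}
\la u,hu\ra\ge-2R\|u\|^2\qquad\text{for }u\in H_0^1(B_j\cap\Lambda),\quad j\in J\setminus\fB.
\end{equation}
No constant below depends otherwise on $V$. The spectrum of $\bH_w$ is discrete, so it is enough to show that $(\bH_w-z)\psi=f$ implies $\|\psi\|\le\kappa_*^{-6}\|f\|$.

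Write $z=E+i\eta$, let $\pi_\alpha$ be the projection on $e_1$ in the factor $\alpha$, and decompose
\[
\bH_w-z=h-E+\mathbf A-iD+iS.
\]
Here $\mathbf A$ is Hermitian, and
\[
D=\eta+\sum_\alpha a_\alpha\chi_\alpha(2\kappa_\alpha\pi_\alpha-\Im w_\alpha)\ge0,\qquad
S=\sum_\alpha a_\alpha\chi_\alpha\frac{\kappa_\alpha^3}{A}\ge0.
\]
All three are multiplication operators in $x$, of norm $O(R)$. Let $\|\cdot\|_j$ be the $L^2$ norm on $B_j\cap\Lambda$, and put
\[
\cD=\la\psi,D\psi\ra,\qquad \cD_j=\la\psi,1_{B_j}D\psi\ra,\qquad \cG=\sum_{j\in J}\kappa_j^3\|\psi\|_j^2 .
\]
The rates of neighboring small bumps are comparable, and none is smaller than $\kappa_*^2$. Hence $S\les\kappa_j^3/A$ on $B_j$, and $\la\psi,S\psi\ra\les\cG/A$. The imaginary part of $\la\psi,(\bH_w-z)\psi\ra=\la\psi,f\ra$ then gives
\begin{equation}\label{e.energy}
\cD\les\cG/A+\|\psi\|\|f\|.
\end{equation}

\smallskip
\noindent\emph{Step 1: one bump}. Fix $\alpha$ and put $g=a_\alpha\kappa_\alpha$. Write $\psi=\psi_0\otimes e_0+\psi_1\otimes e_1$ in the factor $\alpha$, and similarly for $f$. The equation becomes
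\begin{equation}\label{e.components}
(h-E+\mathbf A'-iD_l+iS)\psi_l+g\chi_\alpha\psi_{1-l}=f_l,\qquad l=0,1,
\end{equation}
where $\mathbf A'$ is Hermitian, $D_0\ge0$ and $D_1=D_0+2g\chi_\alpha$. For a smooth real function $\phi$, define the Hermitian form
\[
\cJ_\phi(u,v)=\frac1{2i}\int\nabla\phi\cdot(\bar u\,\nabla v-v\,\nabla\bar u)\,dx,
\]
where products of vectors in the auxiliary space are scalar products.

Let $\theta$ be a smooth real function with $\chi_\alpha=1$ on its support. Pair the equation for $l=1$ with $\theta^2\psi_0$ and the equation for $l=0$ with $\theta^2\psi_1$, and subtract the real parts. The terms containing $V-E+\mathbf A'$ cancel. By the Cauchy--Schwarz inequality for $D_0$ and $S$,
\[
g\|\theta\psi_0\|^2-g\|\theta\psi_1\|^2\le|\cJ_{\theta^2}(\psi_0,\psi_1)|+\la\theta\psi,(D+S)\theta\psi\ra+2g\|\theta\psi_0\|\|\theta\psi_1\|+\|\theta\psi\|\|\theta f\|.
\]
Since $2g\|\theta\psi_1\|^2\le\la\theta\psi,D\theta\psi\ra$, it follows that
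\begin{equation}\label{e.commutator}
g\|\theta\psi\|^2\les|\cJ_{\theta^2}(\psi_0,\psi_1)|+\la\theta\psi,(D+S)\theta\psi\ra+\|\theta\psi\|\|\theta f\|.
\end{equation}

\smallskip
\noindent\emph{Step 2: the current at a good site}. Let $j\in J\setminus\fB$ and $|\nabla\phi|\les1$. On $H_0^1(B_j\cap\Lambda)$, the form $\fq(u)=\la u,(h+3R)u\ra$ is at least $R\|u\|^2$, by \eqref{e.good}. For real $s$,
\[
0\le\fq(e^{is\phi}u)=\fq(u)+s\cJ_\phi(u,u)+\tfrac12s^2\big\||\nabla\phi|u\big\|^2.
\]
Taking $s=\pm\sqrt R$ gives $|\cJ_\phi(u,u)|\les R^{-1/2}\fq(u)$. As $\cJ_\phi$ is Hermitian,
\[
|\cJ_\phi(u,v)|\les R^{-1/2}\fq(u)^{1/2}\fq(v)^{1/2}.
\]
Let $\vartheta\in C_c^\infty(B_j)$ be real, with $|\vartheta|+|\nabla\vartheta|\les1$. By \eqref{e.components} and Young's inequality,
\[
\begin{aligned}
\fq(\vartheta\psi_l)&=\Re\la\vartheta^2\psi_l,(h+3R)\psi_l\ra+\tfrac12\big\||\nabla\vartheta|\psi_l\big\|^2\\
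&\les R\|\psi_l\|_j^2+R^{-1}\big(g^2\|\psi\|_j^2+\|f\|_j^2\big).
\end{aligned}
\]
Combining the last two displays, we get
\begin{equation}\label{e.current}
|\cJ_\phi(\vartheta\psi_0,\vartheta\psi_1)|\les\sqrt R\,\|\psi\|_j\|\psi_1\|_j+\frac{g}{\sqrt R}\|\psi\|_j^2+\|f\|_j\big(\|\psi\|_j+\|f\|_j\big).
\end{equation}

\smallskip
\noindent\emph{Step 3: the small bumps}. Fix a real $\rho\in C_c^\infty((-1,1)^3)$ whose translates $\rho_j=\rho(\cdot-j)$ satisfy $\sum_j\rho_j^2=1$. For $j\in J\setminus\fB$, apply \eqref{e.commutator} to the small bump $j$ with $\theta=\rho_j$. Then apply \eqref{e.current} with $\vartheta=1$ on the support of $\rho_j$.

We have $g=a\kappa_j$, and $\kappa_j\|\psi_1\|_j^2\les\cD_j$ because the bump equals $1$ on $B_j$. Put $\cG_j=\kappa_j^3\|\psi\|_j^2$. After multiplication by $\kappa_j^2$, we obtain
\[
\kappa_j^3\|\rho_j\psi\|^2\les\sqrt{R\,\cG_j\cD_j}+R^{-1/2}\cG_j+\cD_j+\sqrt{\cG_j}\,\|f\|_j+\|f\|_j^2 .
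\]
For $j\in\fB$, the left side equals $\kappa_*^6\|\rho_j\psi\|^2$. Since neighboring rates are comparable, $\cG\les\sum_j\kappa_j^3\|\rho_j\psi\|^2$. Summing over $j$ and absorbing the small multiples of $\cG$ gives
\[
\cG\les R\,\cD+\kappa_*^6\|\psi\|^2+\|f\|^2 .
\]
We now use \eqref{e.energy} and $R\ll A$ to conclude that
\begin{equation}\label{e.small}
\cG+R\,\cD\les\kappa_*^6\|\psi\|^2+R\|\psi\|\|f\|+\|f\|^2 .
\end{equation}

\smallskip
\noindent\emph{Step 4: the large bumps}. Fix a large bump $k$. On $\cS$ there are at most $K^2$ bad sites within distance $3L$ of $Lk$. Since $K^2(2K+10)<L-2$, there is a radius $s\in[L,2L-1]$ such that
\[
\big|\operatorname{dist}(j,Lk)-s\big|>K+4\qquad\text{for all }j\in\fB.
\]
Choose a smooth $\theta_k$, with $0\le\theta_k\le1$ and $|\nabla\theta_k|\les1$, that equals $1$ on $Lk+[-s,s]^3$ and vanishes outside $Lk+[-s-1,s+1]^3$. The bump $k$ equals $1$ on the support of $\theta_k$. We have
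\[
\cJ_{\theta_k^2}(\psi_0,\psi_1)=\sum_j\cJ_{\theta_k^2}(\rho_j\psi_0,\rho_j\psi_1).
\]
Only sites at distance more than $K$ from $\fB$ contribute to this sum, and they have $\kappa_j=\kappa_*$. By \eqref{e.current}, each of them contributes at most $C(\sqrt R\,\kappa_*^{-3}\cG_j+\|f\|_j^2)$.

Apply \eqref{e.commutator} with $g=aL^{-3/2}\kappa_*^2$ and sum over $k$. The supports of the $\theta_k$ have bounded overlap, and $\sum_k\theta_k^2\ge1$ on $\Lambda$. Using \eqref{e.small}, we get
\[
\begin{aligned}
L^{-3/2}\kappa_*^2\|\psi\|^2&\les\sqrt R\,\kappa_*^{-3}\cG+\cD+\|\psi\|\|f\|+\|f\|^2\\
&\les R\kappa_*^3\|\psi\|^2+R^2\kappa_*^{-3}\big(\|\psi\|\|f\|+\|f\|^2\big).
\end{aligned}
\]
Since $RL^{3/2}\kappa_*\to0$, the first term on the right can be absorbed. Thus $\|\psi\|\les R^2L^{3/2}\kappa_*^{-5}\|f\|$, which is at most $\kappa_*^{-6}\|f\|$ for large $K$. \qed

\medskip

\noindent\emph{Proof of Lemma~\ref{l.trunc}}. Let $N_r(E)=r^{-3}\EE[\cN(\Lambda,E)]$, and let $\cN_h$ be the eigenvalue counting function of $h$. Fix $E_1$ with $I\subset[-E_1,E_1]$. Since $\log r\ll R^2$, a union bound gives
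\[
\PP[\|X\|_\infty>x]\le e^{-cx^2}\qquad\text{for }x\ge R.
\]
The field $X$ is independent of $h$, and $\cN_h(E)\le\cN(\Lambda,E+R)$ on the event $\{\|X\|_\infty\le R\}$, which has probability at least $\frac12$. By (F3) and Lemma~\ref{l.count},
\begin{equation}\label{e.Nh}
\EE[\cN_h(E)]\le2\,\EE[\cN(\Lambda,E+R)]\les r^3(E_++R)^{3/2}.
\end{equation}
Taking $E=r$ proves the first assertion.

Lemma~\ref{l.count} also gives $\int_I|N-N_r|\,dE\les r^{-1/2}$. Hence
\[
\Big|\int\phi\,dN-\int\phi\,dN_r\Big|\les r^{-1/2}\|\phi'\|_\infty.
\]
The measure $N_r-m$ is nonnegative, so it remains to show that its mass on $I$ is $O(r^{-1})$.

A normalized eigenfunction $u$ of $H^\Lambda$ with eigenvalue in $I$ satisfies
\[
\|(1-P)u\|\le\|hu\|/r\le(E_1+\|X\|_\infty)/r.
\]
Therefore
\[
\begin{aligned}
(N_r-m)(I)\le{}&r^{-3}\,\EE\Big[\cN(\Lambda,E_1)\Big(\frac{(E_1+\|X\|_\infty)^2}{r^2}+1_{\{\|X\|_\infty>R\}}\Big)\Big]\\
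&+r^{-3}\,\EE\big[\cN(\Lambda,E_1)\,1_{\cS^c\cap\{\|X\|_\infty\le R\}}\big].
\end{aligned}
\]
In the first term, bound $\cN(\Lambda,E_1)$ by $\cN_h(E_1+\|X\|_\infty)$ and use independence and \eqref{e.Nh}. This term is then $O(R^4r^{-2}+e^{-cR^2})$.

For the second term, call $i\in J$ \emph{low} if $\lambda_1(H^{B_i})\le-R$. When $\|X\|_\infty\le R$, every bad site is low. Fix $j\in J$. On $\cS^c\cap\{\|X\|_\infty\le R\}$, one of the cubes $Lk+[-3L,3L]^3$ contains at least $cK^2$ low sites that are at distance at least $5$ from each other and from $j$. Call this last event $\mathscr B_j$. It is independent of $H^{B_j}$. By (F2) and independence,
\[
\PP[\mathscr B_j]\les r^3\big(CL^3e^{-c\sqrt R}\big)^{cK^2}\les e^{-K^2}.
\]
By Lemma~\ref{l.count}, the second term is at most
\[
r^{-3}\sum_{j\in J}\PP[\mathscr B_j]\,\EE[\cN(B_j,E_1+C)]\les e^{-K^2}\les r^{-1}.
\]
This completes the proof. \qed

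\appendix
\section{Technical lemmas}

\subsection{The partition function of the Edwards loop}

\begin{lemma}\label{l.Z}
There is $C>0$ such that $Z(t)\le Ce^{Ct}$ for $t>0$, and $Z(t)\ge e^{-Ct}$ for $t\ge2$. In particular, $\EE[e^{-t\gamma}]<\infty$ for all $t>0$, and $E_*$ is finite.
\end{lemma}

\begin{proof}
For a path $x$ and a time interval $Q$, let $\beta(x,Q)$ be defined as in \eqref{e.beta}, with both integration variables restricted to $Q$ and with $t$ replaced by $|Q|$ in the counterterm. Since $q_\eps\ge0$, this functional is superadditive in $Q$.

The law of the first half of the loop has density at most $2$ with respect to the law of a Brownian motion $B$. By time reversal and the Cauchy--Schwarz inequality,
\[
Z(t)\le2\,\EE\big[e^{-2\beta(B,[0,t/2])}\big].
\]
For $t\ge1$, split $[0,t/2]$ into $\lceil t/2\rceil$ intervals with lengths in $[\frac12,1]$. Their contributions are independent. Their negative exponential moments are bounded uniformly, by scaling and Varadhan's theorem that the renormalized self-intersection local time of $B$ has all negative exponential moments \cite{Va,LG}. This gives the upper bound for $t\ge1$. For $t\le1$ it follows from H\"older's inequality.

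For the lower bound, let $y$ be a circle of length $t$ through the origin, traversed at unit speed. The Cameron--Martin theorem and Jensen's inequality give
\[
\log Z(t)\ge-\tfrac t2-\EE\big[\beta(b+y,[0,t])\big].
\]
The Cameron--Martin density is in $L^2$, so the last expectation equals
\[
\lim_{\eps\to0}\ t\Big(\int_0^{t/2}q_{\eps+s(1-s/t)}(y_s)\,ds-\frac1{2\pi}\log\frac1\eps\Big).
\]
For $t\ge2$, the integral over $s\le1$ is at most $\frac1{2\pi}\log\frac1\eps+C$. The integral over $1\le s\le t/2$ is bounded, because $|y_s|\ge2s/\pi$. Hence $\log Z(t)\ge-Ct$.
\end{proof}

\subsection{Estimates on eigenvalue counting functions}

\begin{lemma}\label{l.count}
In the notation of Section 3, $\cN(\Lambda,E)\le\sum_{j\in J}\cN(B_j,E+C)$. Moreover, for every $r\ge4$, the function $N_r(E)=r^{-3}\EE[\cN(\Lambda_r,E)]$ satisfies $N_r\le N$, and at each continuity point of $N$,
\[
N(E)\le(1+Cr^{-1/2})\,N_r(E+C/r).
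\]
\end{lemma}

\begin{proof}
Let $(\rho_i)$ be smooth real functions supported in cubes $Q_i$, with $\sum\rho_i^2=1$ on a cube $Q$ and $\sum|\nabla\rho_i|^2\le2\sigma$. For $\eps>0$, the IMS formula reads
\[
\la u,H_\eps^Qu\ra=\sum_i\la\rho_iu,H_\eps^{Q_i}\rho_iu\ra-\frac12\sum_i\big\||\nabla\rho_i|u\big\|^2 .
\]
By the min-max principle, each eigenvalue of $H_\eps^Q+\sigma$ is at least the corresponding eigenvalue of $\bigoplus_iH_\eps^{Q_i}$. By (F1) this persists as $\eps\to0$, so
\[
\cN(Q,E)\le\sum_i\cN(Q_i,E+\sigma).
\]
Taking $Q_j=B_j$ proves the first assertion. In the same way, $\cN(Q,E)\ge\sum_i\cN(Q_i,E)$ for disjoint cubes $Q_i\subset Q$.

Apply the lower bound to a tiling by cubes of side $r$. Apply the upper bound to cubes of side $r$ centered on $(r-\sqrt r)\Z^3$, for which one can take $\sigma=C/r$. In both cases the counts in the small cubes form a stationary field with finite range of dependence. Letting $Q\uparrow\R^3$, the law of large numbers and (F3) give both inequalities at continuity points of $N$. The bound $N_r\le N$ extends to all energies by right continuity.
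\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} {\sc R.~Allez and K.~Chouk}, {\em The continuous Anderson hamiltonian in dimension two}, arXiv:1511.02718.

\bibitem{BCKP} {\sc A.~Bovier, M.~Campanino, A.~Klein and J.~F.~Perez}, {\em Smoothness of the density of states in the Anderson model at high disorder}, Comm. Math. Phys., 114 (1988).

\bibitem{BP} {\sc E.~Br\'ezin and G.~Parisi}, {\em Exponential tail of the electronic density of levels in a random potential}, J. Phys. C, 13 (1980).

\bibitem{CZ} {\sc K.~Chouk and W.~van Zuijlen}, {\em Asymptotics of the eigenvalues of the Anderson Hamiltonian with white noise potential in two dimensions}, Ann. Probab., 49 (2021).

\bibitem{CFS} {\sc F.~Constantinescu, J.~Fr\"ohlich and T.~Spencer}, {\em Analyticity of the density of states and replica method for random Schr\"odinger operators on a lattice}, J. Stat. Phys., 34 (1984).

\bibitem{DFS} {\sc M.~Disertori, L.~Fresta and L.~Schonlau}, {\em Density of states for random Schr\"odinger operators with linearly correlated heavy-tailed disorder}, arXiv:2611.30529.

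\bibitem{DKM} {\sc D.~R.~Dolai, M.~Krishna and A.~Mallick}, {\em Regularity of the density of states of random Schr\"odinger operators}, Comm. Math. Phys., 378 (2020).

\bibitem{FHLM} {\sc W.~Fischer, T.~Hupfer, H.~Leschke and P.~M\"uller}, {\em Existence of the density of states for multi-dimensional continuum Schr\"odinger operators with Gaussian random potentials}, Comm. Math. Phys., 190 (1997).

\bibitem{FN} {\sc M.~Fukushima and S.~Nakao}, {\em On spectra of the Schr\"odinger operator with a white Gaussian noise potential}, Z. Wahrsch. Verw. Gebiete, 37 (1977).

\bibitem{Ga} {\sc B.~M.~Garraway}, {\em Nonperturbative decay of an atomic system in a cavity}, Phys. Rev. A, 55 (1997).

\bibitem{GH} {\sc Y.~Gu and J.~Huang}, {\em Chaos expansion of 2D parabolic Anderson model}, Electron. Commun. Probab., 23 (2018).

\bibitem{GKR} {\sc Y.~Gu, T.~Komorowski and L.~Ryzhik}, {\em The Schr\"odinger equation with spatial white noise: the average wave function}, J. Funct. Anal., 274 (2018).

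\bibitem{GX} {\sc Y.~Gu and W.~Xu}, {\em Moments of 2D parabolic Anderson model}, Asymptot. Anal., 108 (2018).

\bibitem{HL15} {\sc M.~Hairer and C.~Labb\'e}, {\em A simple construction of the continuum parabolic Anderson model on $\mathbf R^2$}, Electron. Commun. Probab., 20 (2015).

\bibitem{HL18} {\sc M.~Hairer and C.~Labb\'e}, {\em Multiplicative stochastic heat equations on the whole space}, J. Eur. Math. Soc., 20 (2018).

\bibitem{HK} {\sc D.~Hasler and J.~Koberstein}, {\em On asymptotic expansions of resolvents for Poisson distributed random Schr\"odinger operators}, arXiv:2208.01578.

\bibitem{La} {\sc C.~Labb\'e}, {\em The continuous Anderson hamiltonian in $d\le3$}, J. Funct. Anal., 277 (2019).

\bibitem{LG} {\sc J.-F.~Le~Gall}, {\em Exponential moments for the renormalized self-intersection local time of planar Brownian motion}, in S\'eminaire de Probabilit\'es XXVIII, Springer, 1994.

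\bibitem{Ll} {\sc P.~Lloyd}, {\em Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian: non-existence of localized states}, J. Phys. C, 2 (1969).

\bibitem{Ma} {\sc T.~Matsuda}, {\em Integrated density of states of the Anderson Hamiltonian with two-dimensional white noise}, Stochastic Process. Appl., 153 (2022); arXiv:2011.09180.

\bibitem{MZ} {\sc T.~Matsuda and W.~van Zuijlen}, {\em Anderson Hamiltonians with singular potentials}, arXiv:2211.01199.

\bibitem{Po} {\sc G.~Poirot}, {\em Mean Green's function of the Anderson model at weak disorder with an infra-red cut-off}, Ann. Inst. H. Poincar\'e Phys. Th\'eor., 70 (1999).

\bibitem{Si} {\sc B.~Simon}, {\em Fifteen problems in mathematical physics}, in Perspectives in Mathematics, Birkh\"auser, 1984.

\bibitem{Va} {\sc S.~R.~S.~Varadhan}, {\em Appendix to Euclidean quantum field theory by K.~Symanzik}, in Local Quantum Theory, Academic Press, 1969.

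\bibitem{Vi} {\sc C.~Villani}, {\em Hypocoercivity}, Mem. Amer. Math. Soc., 202 (2009).

\bibitem{We} {\sc F.~Wegner}, {\em Bounds on the density of states in disordered systems}, Z. Phys. B, 44 (1981).

\bibitem{Wi} {\sc D.~V.~Widder}, {\em The Laplace Transform}, Princeton University Press, 1941.

\end{thebibliography}
\end{document}
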